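\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\ko}{\mathbf{k}}
\newcommand{\kR}{\mathbf{k}_{\mathbb{R}}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde{e}}
\newcommand{\tf}{\tilde{f}}
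\newcommand{\tT}{\widetilde{T}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}

\title[Good modules over quantum affine algebras]
{Good modules over quantum affine algebras:\\
Classification, global bases and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kashiwara's conjectural classification of good modules over quantum
affine algebras of untwisted types and their Langlands duals, that is, in all
affine types except $A_{2n}^{(2)}$. Every finite-dimensional simple module with
a crystal lattice is a tensor product of Kirillov--Reshetikhin modules. If it has
a simple crystal base, its crystal is the corresponding tensor product of
Kirillov--Reshetikhin crystals. Conversely, every Kirillov--Reshetikhin module has
a global basis and is good. As an application, we lift the Langlands duality of
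Frenkel--Hernandez for these modules from characters to crystals.
\end{abstract}

\maketitle

\section{Introduction}

Let $U_q'(\g)$ be a quantum affine algebra and let $\mathcal C_\g$ be the
category of its finite-dimensional integrable modules. A module in
$\mathcal C_\g$ is \emph{good} if it carries a bar involution, a crystal base
whose crystal is simple, and a global basis (\cite{K02}). For such modules,
crystal theory controls the poles of $R$-matrices, and families of them are the
input of the quantum affine Schur--Weyl duality functors. Kashiwara and Oh
(\cite{KO}) used these functors to compare categories of modules over $U_q'(\g)$
and over its Langlands dual $U_q'({}^L\g)$, with a view to the conjectures of
Frenkel--Hernandez (\cite{FH}). The good modules used there are the fundamental
ones. One would like to know all good modules, and how they behave under
Langlands duality.

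The expected answer involves the Kirillov--Reshetikhin (KR) modules $W^{r,m}$.
Following the conjectures of \cite{HKOTY,HKOTT} on their crystals, Kashiwara
formulated it in \cite[Introduction]{K05} as follows:
\begin{enumerate}
\item[(I)] every $W^{r,m}$ is good;
\item[(II)] every good module is a tensor product of KR modules.
\end{enumerate}
Statement (I) was proved for $m=1$ in \cite{K02}. For $m>1$, the criterion of
\cite{KMN} was used to construct crystal bases up to signs in nonexceptional
types (\cite{OS}), in types $G_2^{(1)}$ and $D_4^{(3)}$ (\cite{Na18}), and at
further exceptional nodes (\cite{BS,NS}). These works do not produce global
bases. On the other hand, we know of no earlier proof of (II) in any type but
$A_1^{(1)}$, where every simple module is a tensor product of KR modules
(\cite{CP}).

\medskip

In this paper, we prove (I) and (II) when $\g$ is untwisted or is the Langlands
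dual of an untwisted algebra. In fact, (II) holds under a much weaker
hypothesis. Let $v$ be the $q$-adic valuation on the algebraically closed base
field, and put $\kappa_i=\min(1,(\al_i,\al_i)/2)$. Our main results are as
follows.
\begin{enumerate}
\item[(A)] \emph{If a simple module $M$ in $\mathcal C_\g$ has a crystal
lattice, then
\[
M\simeq W^{r_1,m_1}_{a_1}\otimes\cdots\otimes W^{r_t,m_t}_{a_t}
\]
for spectral parameters $a_k$ with $|v(a_k)|\le\kappa_{r_k}$}
(Theorem~\ref{thm:factor}).
\item[(B)] \emph{Every $W^{r,m}$ is good. Its global basis is almost orthonormal
and spans the integral form generated by the dominant extremal vector}
(Theorem~\ref{thm:global}).
\item[(C)] \emph{If the module $M$ in \emph{(A)} has a crystal base with simple
crystal, this crystal is $B^{r_1,m_1}\otimes\cdots\otimes B^{r_t,m_t}$, where
$B^{r,m}$ is the crystal of $W^{r,m}$} (Theorem~\ref{thm:crystal}).
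\end{enumerate}
Thus the crystals of good modules form the free commutative monoid on the KR
crystals (Corollary~\ref{cor:monoid}).

As an application, we construct embeddings
\begin{equation}\label{eq:intro}
B^{r,m}_{{}^L\g}\hookrightarrow B^{r,\gamma_rm}_{\g},\qquad
\te_i\mapsto\te_i^{\,\gamma_i},\quad \tf_i\mapsto\tf_i^{\,\gamma_i},
\end{equation}
where $\gamma_i$ is the lacing number if $\al_i$ is short and is $1$ otherwise
(Theorem~\ref{thm:Langlands}). They respect all arrows, including the
$0$-arrows, and refine the character inequalities for KR modules studied in
\cite{FH}. For related embeddings in nonexceptional types, see \cite{OSS,O13}.

\medskip

Let us describe the proofs. The translations in the affine braid group preserve
every crystal lattice, so their eigenvalues are integral. These eigenvalues can
be read from the $q$-character (compare \cite{GTL}). The resulting inequalities
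force the $q$-strings of $M$ to be nearly concentric, and this gives (A).

For (B), we first show that $W^{r,m}$ has a positive definite form. We borrow
the argument from Tadi\'c (\cite{T}), who obtained the Speh representations of
$p$-adic $GL_n$ from the ends of complementary series. We then construct the
global basis by induction on the norm of the weight, as in \cite[\S6]{K02}. The
difficulty is that the induction offers several candidates for one basis vector.
We attach to each element of the crystal a convex union of alcoves. Its boundary
panels index the candidates, and adjacent panels give the same candidate. The
boundary is connected unless the region lies between two parallel hyperplanes
and fills the space between them. This happens only for weights on the edges of
the weight polytope, where the basis can be written down. The same regions yield
\eqref{eq:intro}. For (C), we combine a Gram determinant with string data, in
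the spirit of the perfect bases of \cite{BK}.

We do not treat type $A_{2n}^{(2)}$, where the rank one subalgebra of type
$A_2^{(2)}$ needs a separate analysis. We also make no claim about abstract
crystals which do not come from modules.

\section{Quantum affine algebras, good modules and $q$-characters}

\subsection{Quantum affine algebras}
Throughout, $\g$ is an affine Kac--Moody algebra not of type $A_{2n}^{(2)}$. We
follow the conventions of \cite{K02}. The index set is $I=\{0\}\sqcup I_0$ with
$I_0=\{1,\dots,n\}$, and the bilinear form is normalized by
$(\delta,\mu)=\lan c,\mu\ran$. Put
\[
q_i=q^{(\al_i,\al_i)/2},\quad d_i=\max\big(1,\tfrac{(\al_i,\al_i)}2\big),\quad
\kappa_i=\min\big(1,\tfrac{(\al_i,\al_i)}2\big),\quad p_i=q^{\kappa_i},
\]
so that $p_i^{d_i}=q_i$. Set $q_s=q^{\min_i\kappa_i}$, $K=\mathbb Q(q_s)$ and
$\A=\Z[q_s^{\pm1}]$.

Let $\ko$ be the algebraic closure of $\mathbb C(q)$ in the field of Puiseux
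series. It has a valuation $v$ with $v(q)=1$, valuation ring $\cO$ and maximal
ideal $\fm$. The series in $\ko$ with real coefficients form a real closed field
$\kR$, in which $q$ is a positive infinitesimal. Unless otherwise stated, a
module is an object of $\mathcal C_\g$, over $\ko$. We use the same letter for a
module over a subfield and for its scalar extension.

The algebra $U=U_q'(\g)$ has the coproduct
\[
\Delta(e_i)=e_i\otimes t_i^{-1}+1\otimes e_i,\qquad
\Delta(f_i)=f_i\otimes1+t_i\otimes f_i .
\]
We write $U_\A$ for its $\A$-form with divided powers, and $U_J$ for the
subalgebra of finite type attached to $J\subsetneq I$. The module $M_a$ is
obtained from $M$ by replacing $e_0,f_0$ with $ae_0,a^{-1}f_0$.

The weights of a module lie in the Euclidean space $\ft$ of level zero weights
modulo $\delta$, with norm $|\cdot|$. The affine Weyl group $\W$ acts on $\ft$
through the finite Weyl group $\W_0$. We shall often use that, if
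$\lan h_i,\mu\ran\ge0$, then
\begin{equation}\label{eq:norm}
|\mu+k\al_i|>|\mu|\ \text{ for } k>0,\qquad
|\mu-k\al_i|>|\mu|\ \text{ for } k>\lan h_i,\mu\ran .
\end{equation}

\subsection{Crystal lattices and good modules}
For $i\in I$, a weight vector has a unique \emph{$i$-string decomposition}
$x=\sum_kf_i^{(k)}x_k$ with $e_ix_k=0$ and $k\le\lan h_i,\wt x_k\ran$. The
Kashiwara operators $\tf_i$ and $\te_i$ replace $f_i^{(k)}$ with $f_i^{(k+1)}$
and $f_i^{(k-1)}$. A \emph{crystal lattice} is a weight graded free
$\cO$-submodule $L$ of full rank which is stable under all $\te_i,\tf_i$. Then
$x\in L$ if and only if all $x_k\in L$. We write $L^\circ=L/\fm L$, and
$x^\circ$ for the reduction of $x\in L$.

A bilinear pairing between two modules is \emph{admissible} if distinct weight
spaces are orthogonal and
\[
(e_ix,y)=(x,q_i^{-1}t_i^{-1}f_iy),\qquad (f_ix,y)=(x,q_i^{-1}t_ie_iy).
\]
Let $\psi$ be the corresponding anti-involution of $U$, and let $M^\dagger$ be
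the dual space of $M$ with the action which makes the pairing admissible. Then
$(M\otimes N)^\dagger=M^\dagger\otimes N^\dagger$ and
$(M_a)^\dagger=(M^\dagger)_{1/a}$. A \emph{polarization} of a module over $K$ or
$\kR$ is a symmetric positive definite admissible form.

Under an admissible pairing, $i$-strings of different lengths are orthogonal. If
$e_ix=e_iy=0$ and $\lan h_i,\wt x\ran=l\ge k$, then
\begin{equation}\label{eq:stringnorm}
(f_i^{(k)}x,f_i^{(k)}y)=q_i^{k(l-k)}\qbin{l}{k}_i\,(x,y),\qquad
q_i^{k(l-k)}\qbin{l}{k}_i\in1+\fm .
\end{equation}
This gives the following standard facts (see \cite[\S2]{KMN}).

\begin{lemma}\label{lem:lattice}\hfill
\begin{enumerate}
\item The dual $L^\dagger$ of a crystal lattice $L$ of $M$ is a crystal lattice
of $M^\dagger$.
\item If a module over $\kR$ has a polarization, then
$L=\{x\mid (x,x)\in\cO\}$ is a crystal lattice over $\cO\cap\kR$. Its reduction
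is a Euclidean space on which $\te_i$ and $\tf_i$ are adjoint.
\end{enumerate}
\end{lemma}

A crystal is \emph{regular} if, for each $J\subsetneq I$, it is a union of
highest weight crystals $B_J(\nu)$ of $U_J$. The group $\W$ acts on it by
operators $S_w$, where $S_i=S_{s_i}$ reverses the $i$-strings. An element $b$ is
\emph{$i$-extremal} if $\eps_i(b)\varphi_i(b)=0$. It is \emph{extremal} if
$S_wb$ is $i$-extremal for all $w$ and $i$. A finite regular crystal is
\emph{simple} if there is a weight $\la$ of multiplicity one such that all
extremal elements have weights in $\W\la$. Tensor products of simple crystals
are simple, and good modules are simple (\cite{AK,K02}).

A (lower) global basis $\{G(b)\}$ of a module $M$ with integral form $M_\A$
satisfies
\begin{equation}\label{eq:global}
\begin{gathered}
\sum_{l\ge k}f_i^{(l)}M_\A=\bigoplus_{\eps_i(b)\ge k}\A\, G(b),\\
f_i^{(k)}G(b)\in G(\tf_i^kb)+\sum_{\eps_i(b')>k}\A\,G(b')
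\quad\text{if }\eps_i(b)=0,
\end{gathered}
\end{equation}
where $G(0)=0$, and likewise for $e_i$ and $\varphi_i$.

\begin{theorem}\label{thm:known}\hfill
\begin{enumerate}
\item {\rm(\cite{K02,N04,BN})} The fundamental module $V(\varpi_i)$ is good and
has a polarization. Its global basis spans a $U_\A$-submodule over $\A$. The
basis vectors $u_\eta$ $(\eta\in\W\varpi_i)$ are permuted by the maximal divided
powers of the $e_j$ and $f_j$.
\item {\rm(\cite{K94}, \cite[Theorem 5.1]{K02})} The level zero extremal weight
module $\mathbb V(\la)$ has a global basis, which is an $\A$-basis of
$U_\A u_\la$. Modulo $\delta$, the extremal elements of its crystal have weights
in $\W\la$.
\item {\rm(\cite[\S8]{K02})} Let $M_1,\dots,M_t$ be good, with crystals $B_k$
and dominant extremal vectors $u_k$. Then $\bigotimes M_k$ is good. Moreover,
the $U[z_1^{\pm1},\dots,z_t^{\pm1}]$-submodule $\mathcal N$ of
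$\bigotimes(M_k)_{z_k}$ generated by $\bigotimes u_k$ has a global basis
$\{z^\nu G(b)\mid \nu\in\Z^t,\ b\in\bigotimes B_k\}$. Its crystal is the tensor
product of the affinizations of the $B_k$.
\end{enumerate}
\end{theorem}

\subsection{$q$-characters and Kirillov--Reshetikhin modules}
Let $x^\pm_{i,k}$ and $h_{i,k}$ be the Drinfeld generators, of weights
$\pm\al_i+kd_i\delta$ and $kd_i\delta$ (\cite{Be,D00}). The joint generalized
eigenvalues of the $t_i$ and $h_{i,k}$ are called \emph{$\ell$-weights}. We
denote by $Y_{i,a}$ the highest $\ell$-weight of $V(\varpi_i)_a$. Thus
$Y_{i,a}=Y_{i,b}$ if and only if $a^{d_i}=b^{d_i}$. This labelling differs from
the usual one by roots of unity and by a shift independent of $i$ (see
\cite{N04} and \cite[\S3.3]{Na21}). The simple $\ell$-roots are multiplicatively
independent and have the form
\begin{equation}\label{eq:A}
A_{i,a}=Y_{i,ap_i}Y_{i,a/p_i}\prod Y_{j,b}^{-1},
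\quad\text{with $|v(b/a)|<\kappa_i$ in each factor.}
\end{equation}

The monomial $\pi^{i,m}_a=\prod_{k=1}^mY_{i,ap_i^{m+1-2k}}$ is called a
\emph{$q$-string}. Every dominant monomial is uniquely a product of $q$-strings
\emph{in general position}. This means that the union of two of them is never a
$q$-string properly containing both. We use the following facts.
\begin{enumerate}
\item[(Q1)] (\cite{FR,FM,H10}) The simple modules $\sL(\pi)$ are indexed by the
dominant monomials $\pi$. The $q$-character is an injective ring homomorphism on
the Grothendieck ring. Each $\ell$-weight of $\sL(\pi)$ is $\pi$ times a product
of $A_{j,b}^{-1}$'s.
\item[(Q2)] (\cite{CP,FM,H10}) The terms of the $q$-character of $\sL(\pi)$
which involve no $A_{j,b}^{-1}$ with $j\ne i$ add up to
\[
\pi\prod_{(m,a)}\Big(\sum_{l=0}^m\prod_{k=1}^lA^{-1}_{i,ap_i^{m+2-2k}}\Big).
\]
The product runs over the $q$-strings $\pi^{i,m}_a$ of $\pi$ at the node $i$.
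\item[(Q3)] (\cite{N03}, \cite[Lemma 4.4]{H06}, \cite{H10}) In every non-highest
$\ell$-weight of $\sL(\pi^{i,m}_a)$, the product in (Q1) contains
$A^{-1}_{i,ap_i^m}$.
\item[(Q4)] The highest $\ell$-weight of a simple submodule of
$\sL(\pi)\otimes M$ is $\pi\pi'$ for some $\ell$-weight $\pi'$ of $M$.
\end{enumerate}
We recall the reason for (Q4) (cf.\ \cite[\S6]{FM}). Conjugate $\Delta$ by the
operator $q^{\pm(\wt,\wt)}$ which turns it into the coproduct of
\cite{D98,D00}, and grade the tensor product by the height of the weight of the
first factor. By the formulas there, $\Delta(x^+_{i,k})-x^+_{i,k}\otimes1$
$(k\ge0)$ does not raise the degree, and
$\Delta(h_{i,k})-h_{i,k}\otimes1-1\otimes h_{i,k}$ $(k>0)$ lowers it. So the top
component of a highest $\ell$-weight vector is killed by the
$x^+_{i,k}\otimes1$. It is therefore $u\otimes y$, where $u$ is highest in
$\sL(\pi)$ and $y$ is a joint eigenvector of the $h_{i,k}$.

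The \emph{KR module} $W^{r,m}$ is the submodule, defined over $K$, of
\begin{equation}\label{eq:fusion}
V(\varpi_r)_{p_r^{1-m}}\otimes V(\varpi_r)_{p_r^{3-m}}\otimes\cdots\otimes
V(\varpi_r)_{p_r^{m-1}}
\end{equation}
generated by $u=u_{\varpi_r}^{\otimes m}$. It is simple (\cite{K02,OS}), and
$W^{r,m}_a=\sL(\pi^{r,m}_a)$. The module $W^{r,0}$ is trivial.

A simple module is the composition factor of highest weight in a tensor product
of fundamental modules, and $V(\varpi_i)^\dagger\simeq V(\varpi_i)$. Hence
\begin{equation}\label{eq:dagger}
\sL(\pi)^\dagger\simeq\sL(\pi^\dagger),\qquad\text{where }
Y_{i,a}^\dagger=Y_{i,1/a}.
\end{equation}

\subsection{Simple tensor products}
The next lemma is a variant of the commutation of nested $i$-boxes in
\cite{KKOP}.

\begin{lemma}\label{lem:window}
Suppose that every variable $Y_{j,c}$ of a dominant monomial $\pi$ satisfies
$|v(c/a)|\le(m+1)\kappa_i$ and differs from $Y_{i,ap_i^{\pm(m+1)}}$. Then
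$\sL(\pi)\otimes W^{i,m}_a$ is simple.
\end{lemma}

\begin{proof}
Let $\pi'=\pi^{i,m}_a\prod A_{j,b}^{-1}$ be a non-highest $\ell$-weight of
$W^{i,m}_a$, and let $R$ be the maximum of $v(b)+\kappa_j$ over these factors.
By (Q3), $R\ge v(a)+(m+1)\kappa_i$. By \eqref{eq:A}, for each factor which
attains the maximum, $Y_{j,bp_j}$ has a negative exponent in $\pi'$. If the
inequality is strict, this variable does not occur in $\pi$. If it is an
equality, we may take the variable $Y_{i,ap_i^{m+1}}$, which does not occur in
$\pi$ either. So $\pi\pi'$ is not dominant.

By (Q4), every non-zero submodule of $\sL(\pi)\otimes W^{i,m}_a$ contains the
one-dimensional highest weight space. By \eqref{eq:dagger}, the hypothesis is
invariant under $\dagger$. So the highest weight also occurs in every non-zero
quotient, and the module is simple.
\end{proof}

\begin{corollary}\label{cor:simple}
Let $|v(a_k)|\le\kappa_{r_k}$ for $1\le k\le t$. Assume that these inequalities
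are all strict, or that the $q$-strings $\pi^{r_k,m_k}_{a_k}$ are in general
position. Then $\bigotimes_kW^{r_k,m_k}_{a_k}$ is simple.
\end{corollary}

\begin{proof}
By (Q1) we may reorder the factors so that $m_k\kappa_{r_k}$ is weakly
increasing. We use induction on $t$, and write $W^{i,m}_a$ for the last factor.
A variable $Y_{j,c}$ of the $k$-th $q$-string satisfies
$|v(c)|\le m_k\kappa_{r_k}\le m\kappa_i$. Hence $|v(c/a)|\le(m+1)\kappa_i$, and
in the first case this is strict. A $q$-string of length at most $m$ containing
one of $Y_{i,ap_i^{\pm(m+1)}}$ is not in general position with $\pi^{i,m}_a$. So
Lemma~\ref{lem:window} applies in both cases.
\end{proof}

\section{Translations and modules with crystal lattices}

In this section, we compute the eigenvalues of the translations in the braid
group and deduce (A).

\subsection{Braid group operators}
Let $T_i$ be the operator $T'_{i,1}$ of \cite[Chapter 5]{L}. If $e_ix=0$ and
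$\lan h_i,\wt x\ran=l$, then
\[
T_i(f_i^{(k)}x)=(-1)^kq_i^{k(l-k+1)}f_i^{(l-k)}x .
\]
Define $\tT_i=(-q_i)^{\min(0,\lan h_i,\mu\ran)}\,T_i$ on $M_\mu$. Both operators
preserve every crystal lattice. On the reduction, $\tT_i$ exchanges the two ends
of each $i$-string and kills its other elements. The operator $T_i$ sends the
top of each $i$-string to its bottom and kills its other elements.

The $T_i$ satisfy the braid relations, so $T_w$ is defined for $w\in\W$. Along a
reduced word for $w$, the product of the $\tT_i$ on $M_\mu$ equals
\begin{equation}\label{eq:Tw}
\tT_w=T_w\prod_{\beta>0,\ w\beta<0}
\big(-q^{(\beta,\beta)/2}\big)^{\min(0,\lan\beta^\vee,\mu\ran)} .
\end{equation}
Hence it is also independent of the reduced word.

Let $\widetilde Q\subset\ft$ be the lattice of translations $t(\xi)\in\W$, where
$t(\xi)\beta=\beta-(\beta,\xi)\delta$ for a root $\beta$. The length of $t(\xi)$
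is $\W_0$-invariant, and $\ell(t(k\xi))=k\,\ell(t(\xi))$ for $k\ge0$. A positive
root $\beta$ inverted by $t(\xi)$ satisfies $(\beta,\xi)>0$. For dominant
$\omega\in\widetilde Q$, we put $\Theta_\omega=T_{t(\omega)}$. By \eqref{eq:Tw},
\begin{equation}\label{eq:dom}
\Theta_\omega=\tT_{t(\omega)}\quad\text{on $M_\mu$ if $\mu$ is dominant.}
\end{equation}

\begin{proposition}\label{prop:eigen}
Suppose that $M=\sL(\pi)$ has a crystal lattice, and let
$\pi'=\pi\prod_kA^{-1}_{i_k,b_k}$ be an $\ell$-weight of $M$. For dominant
$\omega\in\widetilde Q$, the operator $\Theta_\omega$ has a single eigenvalue on
the $\ell$-weight space of $\pi'$. Its valuation is
\[
\sum_k(\al_{i_k},\omega)\,v(b_k).
\]
In particular, this sum is non-negative.
\end{proposition}

\begin{proof}
Put $n_i=(\al_i,\omega)/d_i\in\Z$. The Drinfeld generators are defined as the
translates of $e_i$ and $f_i$ under the braid group (\cite{Be,D00}). The braid
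operators used there differ from ours by characters of the weight. Hence, on
every module,
\[
\Theta_\omega\, x^\pm_{i,k}\,\Theta_\omega^{-1}
=\zeta_i^{\mp1}x^\pm_{i,k\mp n_i}
\]
for a constant $\zeta_i$ depending only on $i$ and $\omega$. In particular,
$\Theta_\omega$ commutes with the $h_{j,l}$.

Let $X_i\subset\operatorname{End}(M)$ be the span of the $x^-_{i,k}$. The shift
$x^-_{i,k}\mapsto x^-_{i,k+1}$ is a multiple of $\operatorname{ad}h_{i,1}$, so it
is a well-defined automorphism of $X_i$. Each $\operatorname{ad}h_{j,l}$ acts on
$X_i$ as a multiple of a power of this shift. Decompose
$X_i=\bigoplus X_{i,b}$ into generalized eigenspaces of the shift. The Drinfeld
relations show that we can index them so that $X_{i,b}$ multiplies
$\ell$-weights by $A_{i,b}^{-1}$ and has eigenvalue a fixed multiple of
$b^{d_i}$. Therefore conjugation by $\Theta_\omega$ has on $X_{i,b}$ the single
eigenvalue $\zeta_i'\,b^{(\al_i,\omega)}$, where $\zeta'_i$ depends only on $i$
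and $\omega$.

The module $M$ is spanned by products of elements of the $X_{i,b}$ applied to the
highest vector $u$. If $\Theta_\omega u=\theta u$, the only eigenvalue on the
$\ell$-weight space of $\pi'$ is thus
$\theta\prod_k\zeta'_{i_k}b_k^{(\al_{i_k},\omega)}$.

To find $\zeta'_i$, take $M=V(\varpi_i)$. There $\tT_{t(\omega)}$ fixes every
$u_\eta$, so $\theta=1$. For $\mu=s_i\varpi_i$, the roots which contribute to
\eqref{eq:Tw} are $\al_i+kd_i\delta$ with $0\le k<n_i$. So $\Theta_\omega$ acts
on $u_\mu$ by $\pm q_i^{n_i}=\pm p_i^{(\al_i,\omega)}$. Since $u_\mu$ has
$\ell$-weight $Y_{i,1}A_{i,p_i}^{-1}$, we get $\zeta'_i=\pm1$.

Now let $L$ be a crystal lattice of $M$ and let $\la$ be the highest weight. For
$\eta\in\W\la$, the operator $\tT_i$ maps $L_\eta$ onto $L_{s_i\eta}$. So
$v(\theta)=0$ by \eqref{eq:dom}. Finally, $\Theta_\omega L\subset L$, so the
eigenvalues of $\Theta_\omega$ lie in $\cO$.
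\end{proof}

\subsection{Factorization}

\begin{theorem}\label{thm:factor}
Suppose that $\sL(\pi)$ has a crystal lattice. Write
$\pi=\prod_k\pi^{r_k,m_k}_{a_k}$ with $q$-strings in general position. Then
$|v(a_k)|\le\kappa_{r_k}$ for all $k$, and
\[
\sL(\pi)\simeq\bigotimes_kW^{r_k,m_k}_{a_k}.
\]
\end{theorem}

\begin{proof}
Let $\pi^{i,m}_a$ be one of the $q$-strings. By (Q2),
$\pi\prod_{k=1}^mA^{-1}_{i,ap_i^{m+2-2k}}$ is an $\ell$-weight. For regular
dominant $\omega$, the corresponding eigenvalue of $\Theta_\omega$ has valuation
\begin{equation}\label{eq:val}
m\,(\al_i,\omega)\,\big(v(a)+\kappa_i\big).
\end{equation}
Hence $v(a)\ge-\kappa_i$. By Lemma~\ref{lem:lattice} and \eqref{eq:dagger}, the
same argument applies to $\pi^\dagger$, and gives $v(a)\le\kappa_i$. The tensor
product is now simple by Corollary~\ref{cor:simple}, and its highest
$\ell$-weight is $\pi$.
\end{proof}

Crystal lattices pass to subquotients. So the theorem describes all composition
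factors of any module with a crystal lattice.

\section{Polarizations of Kirillov--Reshetikhin modules}

In this section and the next two, we write $W=W^{r,m}$, $\la=m\varpi_r$ and
$p=p_r$.

\subsection{Complementary series}

\begin{proposition}\label{prop:positive}
The module $W$ has a polarization with $(u,u)=1$. For $a\in\kR$ with $p<a\le1$,
the module $W_a\otimes W_{1/a}$ is simple and has a polarization.
\end{proposition}

\begin{proof}
A simple module $M\simeq M^\dagger$ with highest vector $x$ has a unique
admissible form with $(x,x)=1$. It is symmetric and non-degenerate, and
$(Px,Qx)$ is the coefficient of $x$ in $\psi(P)Qx$ for $P,Q\in U$. By
\eqref{eq:dagger} and Lemma~\ref{lem:window}, this applies to $W$ and to
$W_a\otimes W_{1/a}$ for $p<a\le1$.

We prove positivity by induction on $m$, starting from
Theorem~\ref{thm:known}(1). Suppose that the form on $W$ is positive, and put
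$x=u\otimes u$. The values $(Px,Qx)$ on $W_a\otimes W_{1/a}$ are Laurent
polynomials in $a$. Vectors $P_kx$ which form a basis for one value of $a$ do so
for all but finitely many values. Hence the signature is a locally constant
semialgebraic function on the interval $(p,1]$ of $\kR$, and so it is constant.
At $a=1$ the form is the product form. Thus it is positive on the whole
interval.

By continuity, the coefficient of $x$ in $\psi(P)Px$ is non-negative at $a=p$.
This coefficient can be computed in the composition factor of highest weight of
$W_p\otimes W_{1/p}$. We have
\[
\pi^{r,m}_p\,\pi^{r,m}_{1/p}=\pi^{r,m-1}_1\,\pi^{r,m+1}_1 ,
\]
so this factor is $W^{r,m-1}\otimes W^{r,m+1}$ by Lemma~\ref{lem:window}. Its
form is non-degenerate and positive semidefinite, hence positive. It is the
product of the forms of the two factors. Restricting to $u\otimes W^{r,m+1}$
completes the induction.
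\end{proof}

Let $L$ be the crystal lattice of $W$ given by Lemma~\ref{lem:lattice}(2).

\begin{proposition}\label{prop:gap}
Let $\mu$ be a weight of $W$ and $\xi\in\widetilde Q$. Suppose that $y\mu$ and
$y\xi$ are both dominant for some $y\in\W_0$. If $\tT_{t(\xi)}$ is not nilpotent
on $L^\circ_\mu$, then $(\la-y\mu,y\xi)=0$.
\end{proposition}

\begin{proof}
If $i\in I_0$ and $(\al_i,\xi)\ge0$, the lengths add on both sides of
$s_it(\xi)=t(s_i\xi)s_i$. Hence $\tT_i\tT_{t(\xi)}=\tT_{t(s_i\xi)}\tT_i$. So the
eigenvalues of $\tT_{t(\xi)}$ on $W_\mu$ depend only on the $\W_0$-orbit of
$(\xi,\mu)$. We may therefore assume that $y=1$. By \eqref{eq:dom},
$\Theta_\xi$ then has an eigenvalue of valuation $0$ on $W_\mu$.

By Proposition~\ref{prop:eigen}, there is an $\ell$-weight
$\pi^{r,m}_1\prod A^{-1}_{i_k,b_k}$ of weight $\mu$ with
$\sum(\al_{i_k},\xi)v(b_k)=0$. Put $a=p^{1/2}$. The simple module
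$W_a\otimes W_{1/a}$ has a crystal lattice by Proposition~\ref{prop:positive},
and it has the $\ell$-weight
$\pi^{r,m}_a\pi^{r,m}_{1/a}\prod A^{-1}_{i_k,b_k/a}$. A second application of
Proposition~\ref{prop:eigen} gives $-v(a)\sum(\al_{i_k},\xi)\ge0$. As $v(a)>0$
and $\sum\al_{i_k}=\la-\mu$, the assertion follows.
\end{proof}

\subsection{Integral forms}
Put $W_\A=U_\A u$. By \eqref{eq:fusion} and Theorem~\ref{thm:known}(1), its
$\la$-weight space is $\A u$. Since $\psi$ preserves $U_\A$, we get
\begin{equation}\label{eq:integral}
(W_\A,W_\A)\subset\A .
\end{equation}

Twisting by the bar involution of $U$ sends $V(\varpi_r)_{p^k}$ to
$V(\varpi_r)_{p^{-k}}$, and it reverses tensor products up to isomorphism. So it
preserves the isomorphism class of $W$. Hence $W$, over $K$, has a bar
involution with $\overline u=u$.

The first step in the next proof is taken from \cite{KMN}.

\begin{proposition}\label{prop:signed}
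There is a subset $B^\pm$ of $L^\circ$ such that
\begin{enumerate}
\item $B^\pm$ consists of an orthonormal basis of weight vectors and their
negatives, and its elements lift to vectors defined over $K$;
\item $B^\pm$ contains the reduction of each $x\in W_\A$ with
$(x,x)\in1+\fm$;
\item $B^\pm\cup\{0\}$ is stable under all $\te_i,\tf_i$, and
$B^{r,m}:=B^\pm/\{\pm1\}$ is a simple crystal.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\A'\subset\Z((q_s))$ be obtained from $\A$ by inverting all non-zero quantum
integers. The terms of the $i$-string decomposition of a vector in $\A'W_\A$ lie
in $\A'W_\A$. By \eqref{eq:integral}, the form is $\Z$-valued on the image of
$\A'W_\A\cap L$ in $L^\circ$. Let $B^\pm$ be the set of vectors of norm one in
this image. Two of them are equal, opposite or orthogonal. None is an orthogonal
sum of two non-zero vectors of the image. So each is a weight vector with a
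single term in its $i$-string decomposition. By \eqref{eq:stringnorm},
$B^\pm\cup\{0\}$ is stable under $\te_i$ and $\tf_i$.

By adjointness, the orthogonal complement $X$ of $B^\pm$ is stable as well.
Suppose that $X\ne0$, and choose a dominant weight $\mu$ of $X$ of maximal norm.
By \eqref{eq:norm}, $\tT_i$ maps $X_{w\mu}$ bijectively onto $X_{s_iw\mu}$ for
all $i$ and $w$. Proposition~\ref{prop:gap} with regular $\xi$ gives $\mu=\la$.
This is impossible because $u^\circ\in B^\pm$. So $X=0$.

For $J\subsetneq I$, we have an orthogonal decomposition
\begin{equation}\label{eq:isotypic}
W=\bigoplus_\nu V_J(\nu)\otimes H_\nu ,
\end{equation}
where $V_J(\nu)$ is the simple $U_J$-module and $H_\nu$ is the space of
$U_J$-highest vectors of weight $\nu$. The crystal base $(L_J(\nu),B_J(\nu))$ is
orthonormal for the polarization of $V_J(\nu)$ (\cite{K91}). Hence
$L=\bigoplus L_J(\nu)\otimes(L\cap H_\nu)$, and each $J$-highest element of
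$B^\pm$ generates a copy of some $B_J(\nu)$ inside $B^\pm$. Thus $B^{r,m}$ is
regular. An extremal element is killed by no $\tT_w$. If its weight is dominant,
this weight is $\la$ by Proposition~\ref{prop:gap}. So $B^{r,m}$ is simple.
\end{proof}

From now on we regard $W$ and $L$ as defined over $K$ and $\cO\cap K$.

\section{Convex regions attached to crystals}

\subsection{Open and closed panels}
The group $\W$ acts on an affine space $E$ with direction $\ft$, with closed
fundamental alcove $\mathcal A$. We identify $w\in\W$ with the alcove
$w^{-1}\mathcal A$. The alcoves $w$ and $s_iw$ meet along a face of codimension
one, the \emph{panel} $(w,i)$.

Let $B$ be the crystal of a module with a crystal base, or let $B=B^{r,m}$. In
both cases the $\tT_w$ act on $B\cup\{0\}$.

\begin{definition}
Let $b\in B$. The panel $(w,i)$ is \emph{open} for $b$ if $S_wb$ is
$i$-extremal, and \emph{closed} otherwise. We put
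\[
D(b)=\{w\in\W\mid\tT_wb\ne0\},
\]
and denote by $|D(b)|\subset E$ the union of these alcoves.
\end{definition}

We call a word $\bi=(i_1,\dots,i_l)$ \emph{complete} for $B$ if
$\te_{i_l}^{\max}\cdots\te_{i_1}^{\max}b$ is extremal for all $b\in B$. The
exponents $(n_1,\dots,n_l)$ which occur here are the \emph{string data} of $b$.
If $B$ is simple, then $b$ is determined by its weight and its string data.

\begin{lemma}\label{lem:convex}\hfill
\begin{enumerate}
\item For $w\in D(b)$, we have $s_iw\in D(b)$ if and only if the panel $(w,i)$
is open. Moreover, $D(S_wb)=D(b)w^{-1}$.
\item $|D(b)|$ is an intersection of half-spaces bounded by root hyperplanes.
\item If $\xi\in\widetilde Q$ is regular and $t(k\xi)\in D(b)$ for all $k\ge0$,
then $b$ is extremal. In particular, $|D(b)|$ is never a half-space.
\item Every word can be extended to a complete word.
\end{enumerate}
\end{lemma}

\begin{proof}
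(1) By \eqref{eq:Tw}, $w\in D(b)$ if and only if one minimal gallery from $1$ to
$w$ crosses only open panels, and then all of them do. This gives the first
claim when $\ell(s_iw)>\ell(w)$. When $\ell(s_iw)<\ell(w)$, some minimal gallery
ends with the panel $(w,i)$, so both conditions hold. Thus $D(b)$ is the set of
alcoves joined to $1$ through open panels, and the second claim follows.

(2) By (1), $D(b)$ contains every minimal gallery between two of its alcoves.
Such a set is an intersection of half-spaces (\cite[\S3.6]{AB}).

(3) Choose $k>0$ with $S_{t(k\xi)}b=b$. By (1), $|D(b)|$ is invariant under
translation by $k\xi$. No half-space as in (2) contains a line in a regular
direction. So $D(b)=\W$, and all panels are open.

(4) The operators $\te_i^{\max}$ preserve the set of extremal elements. So it is
enough to bring one element $b$ to an extremal one. Among the elements obtained
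from $b$ by these operators, choose $b'$ whose weight $\mu$ has maximal norm. By
\eqref{eq:norm}, all elements obtained from $b'$ are $i$-extremal for every $i$.
Take a regular $\xi$ such that $-\xi$ and $\mu$ lie in one closed Weyl chamber.
When a reduced word for $t(k\xi)$ is applied to $b'$, each $S_i$ acts as
$\te_i^{\max}$. So $b'$ is extremal by (3).
\end{proof}

\subsection{Slabs}
A \emph{slab} is the region between two parallel hyperplanes. An \emph{edge
weight} of $W$ is a weight $w(\la-k\al_r)$ with $w\in\W$ and $0\le k\le m$. By
(Q2), edge weights have multiplicity one, and $\la-k\al_i$ is not a weight for
$i\in I_0\setminus\{r\}$ and $k>0$.

\begin{proposition}\label{prop:slab}
Let $b\in B^{r,m}$, and suppose that $\mu=\wt b$ is not an edge weight. Then the
boundary of $|D(b)|$ is non-empty. Any two boundary panels are joined by a chain
of boundary panels in which consecutive ones share a face of codimension two.
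\end{proposition}

\begin{proof}
If $n=1$, every weight is an edge weight, so $n\ge2$. The crystal is simple, so
$b$ is not extremal and $|D(b)|\ne E$. The boundary of a closed convex set with
non-empty interior is a topological manifold, and it is connected unless the set
is a slab. In a connected triangulated manifold, any two top simplices are
joined by a chain as in the statement. So it suffices to show that $|D(b)|$ is
not a slab.

Suppose that it is, and let $H$ be one of its boundary hyperplanes. The root
hyperplanes form the affine arrangement of a reduced root system. Hence $H$
contains a special point $x$, that is, a point lying on a root hyperplane of
each direction. Let $C\subset\ft$ be a closed Weyl chamber containing $\mu$. One
of the cones $x\pm C$ lies on the same side of $H$ as the slab. The alcove $w$
with vertex $x$ in this cone belongs to $D(b)$.

Let $J\subsetneq I$ index the panels of $w$ through $x$. The weight of $S_wb$ is
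$J$-dominant or $J$-antidominant. Suppose that none of these panels lies in $H$.
Then they are all open, so $S_wb$ is $J$-highest or $J$-lowest. By regularity,
every panel through $x$ is then open. This contradicts $x\in H$. Hence $H$ is
parallel to a wall of $C$.

Choose $\xi\in\widetilde Q$ in the relative interior of this wall of $C$. The
slab is invariant under translation by $\xi$, so no power of $\tT_{t(\xi)}$
kills $b$. Take $y\in\W_0$ such that $yC$ is dominant. Then
$(\la-y\mu,y\xi)=0$ by Proposition~\ref{prop:gap}. Exactly one simple root
$\al_i$ $(i\in I_0)$ is orthogonal to $y\xi$. Hence
$y\mu\in\la-\Z_{\ge0}\al_i$, and $\mu$ is an edge weight. This is a
contradiction.
\end{proof}

We shall combine this with the following consequence of convexity. Suppose that
two boundary panels share a face of codimension two, of type $J$ with $|J|=2$.
Then the alcoves of $D(b)$ around this face form a gallery from one panel to the
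other, which crosses only open panels with types in $J$.

\section{Global bases of Kirillov--Reshetikhin modules}

In this section, we prove (B).

\begin{theorem}\label{thm:global}
The form $W_\A$ has an $\A$-basis $\{G(b)\mid b\in B^{r,m}\}$ such that
\[
\overline{G(b)}=G(b),\qquad (G(b),G(b'))\in\delta_{b,b'}+q_s\Z[q_s],
\]
and such that the $G(b)^\circ$ form a crystal base isomorphic to $B^{r,m}$. In
particular, $W^{r,m}$ is good.
\end{theorem}

Write $B=B^{r,m}$ and $|b|=|\wt b|$. Let $\cE(b)$ be the set of bar-invariant
weight vectors in $W_\A\cap L$ whose reduction is one of the two elements of
$B^\pm$ over $b$. We have to choose one vector in each $\cE(b)$.

\subsection{Two lemmas}

\begin{lemma}\label{lem:edge}
For the elements $b$ of edge weight, one can choose $G(b)\in\cE(b)$ so that, for
each $i\in I$, one of the following holds:
\begin{enumerate}
\item[(a)] $G(b)$ is killed by $e_i$ or by $f_i$, and $G(S_ib)=\tT_iG(b)$;
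\item[(b)] $G(b)=f_i^{(k)}G(b')$, where $\wt b'\in\W\la$,
$\lan h_i,\wt b'\ran=m$ and $0<k<m$.
\end{enumerate}
Case {\rm(b)} occurs exactly when $\wt b$ lies in the interior of an edge
parallel to $\al_i$.
\end{lemma}

\begin{proof}
Let $\mu=w(\la-k\al_r)$, $\eta=w\varpi_r$ and $\eta'=ws_r\varpi_r$. The
$\mu$-weight space of \eqref{eq:fusion} is spanned by pure tensors in $u_\eta$
and $u_{\eta'}$. Call $x\in W_\mu$ \emph{normalized} if its coordinates in this
basis are non-negative and $(x,x)=q_r^{k(m-k)}\qbin{m}{k}_r$. Since
$\dim W_\mu=1$, there is at most one normalized vector of weight $\mu$.

Suppose that $\al_i=\pm w\al_r$ in $\ft$. Then the edge is an $i$-string. By
\eqref{eq:stringnorm} and the formula for $\Delta(f_i)$, the divided powers of
$f_i$ send a normalized vector at the top of this string to normalized vectors.

Suppose that $\al_i\ne\pm w\al_r$. The reflection $s_r$ permutes the positive
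roots other than $\al_r$. So $\lan h_i,\eta\ran$ and $\lan h_i,\eta'\ran$ are
both $\ge0$ or both $\le0$. In this case, and also when $k\in\{0,m\}$, the
$\mu$-weight space is killed by $e_i$ or by $f_i$. On it, $\tT_i$ is the maximal
divided power. This operator is an isometry on $W_\mu$, and it sends pure
tensors to positive multiples of pure tensors. So it preserves normalized
vectors.

Starting from $u$, these two operations reach all edge weights. The resulting
vectors are bar-invariant and lie in $W_\A$. We take them as the $G(b)$.
\end{proof}

For $\rho\ge0$, let $W_\A^{>\rho}$ and $W_\A^{\rho}$ be the sums of the weight
spaces of $W_\A$ with $|\mu|>\rho$ and with $|\mu|=\rho$.

\begin{lemma}\label{lem:generate}
Let $\rho<|\la|$ and let $X\subset W_\A^\rho$ be a weight graded $\A$-submodule.
Suppose that $X$ contains each vector of $W^\rho_\A$ of the form $e_i^{(k)}x$ or
$f_i^{(k)}x$ with $x\in W_\A^{>\rho}\oplus X$. Then $X=W_\A^\rho$.
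\end{lemma}

\begin{proof}
Since $u$ is extremal, there is a surjection $\mathbb V(\la)\to W$ sending
$u_\la$ to $u$. By Theorem~\ref{thm:known}(2), $W_\A^\rho$ is spanned by the
images $g(c)$ of the global basis vectors with $|c|=\rho$, and no such $c$ is
extremal. If $c$ is not $i$-extremal for some $i$, then $g(c)\in X$ by
\eqref{eq:norm} and \eqref{eq:global}. If $c$ is $i$-extremal, then
\eqref{eq:global} shows that $g(c)$ is a divided power applied to $g(S_ic)$,
modulo vectors $g(c')$ with $c'$ not $i$-extremal. So we conclude by induction
on the least number of reflections $S_j$ which bring $c$ to an element that
fails to be $i$-extremal for some $i$.
\end{proof}

\subsection{Bases for subalgebras of rank at most two}
In the rest of this section, $J$ is a proper subset of $I$ with $1\le|J|\le2$.
We write $i$ for $\{i\}$ in subscripts.

\begin{definition}
A \emph{$J$-basis} is a subset $\bG$ of $\bigcup_b\cE(b)$, with at most one
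element in each $\cE(b)$, such that $\A\bG$ is stable under $U_{J,\A}$ and
$\bG^\circ\cup\{0\}$ is stable under $\te_j,\tf_j$ for $j\in J$.
\end{definition}

The reduction $\bG^\circ$ is orthonormal. Hence
\begin{equation}\label{eq:unique}
\text{a bar-invariant vector in $\A\bG\cap L$ is determined by its reduction.}
\end{equation}

We go through the norms $\rho$ of the weights of $W$ in decreasing order. The
induction hypothesis is as follows.
\begin{enumerate}
\item[(H)] Vectors $G(b)\in\cE(b)$ have been chosen for $|b|>\rho$, and they
form a basis of $W_\A^{>\rho}$. For each $J$, they are contained in a $J$-basis
$\bG_J$ with $\A\bG_J=U_{J,\A}W_\A^{>\rho}$.
\end{enumerate}
It is vacuous for $\rho=|\la|$. Assume (H). The span $N_J$ of $\bG_J$ over $K$
is the part of \eqref{eq:isotypic} with $|\nu|>\rho$. So $\bG_J$ meets $\cE(b)$
exactly when the highest weight of the $J$-component of $b$ has norm $>\rho$.
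For $i\in J$, an element of $\bG_i$ lies in $\A\bG_J$ and reduces to some
$\tf_i^kG(b)^\circ$ with $|b|>\rho$. Thus $\bG_i\subset\bG_J$ by
\eqref{eq:unique}.

Let $x\in W_\A$ be a bar-invariant weight vector, and suppose that its
orthogonal projection $x^\perp$ to $N_J^\perp$ lies in $L$. Write
$x-x^\perp=\sum_{g\in\bG_J}c_gg$. The Gram matrix of $\bG_J$ has entries in
$\Z[q_s]$ and reduces to the identity. Together with \eqref{eq:integral}, this
gives $c_g\in\Z((q_s))$. Let $c'_g\in\A$ be the bar-invariant element with
$c_g-c'_g\in\fm$, and put
\[
[x]_J=x-\sum c'_g\,g .
\]
This is the unique bar-invariant vector in $x+\A\bG_J$ which is congruent to
$x^\perp$ modulo $q_sL$.

\begin{lemma}\label{lem:extend}
Let $b_1,\dots,b_l$ be distinct $J$-highest elements with $|b_k|=\rho$, and let
$g_k\in\cE(b_k)$. Then $\bG_J\cup\{g_1,\dots,g_l\}$ is contained in a $J$-basis
which spans $\A\bG_J+\sum_kU_{J,\A}\,g_k$.
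\end{lemma}

\begin{proof}
Put $\mu_k=\wt b_k$. By \eqref{eq:norm}, the vectors $e_j^{(a)}g_k$ $(a>0)$ and
$f_j^{(a)}g_k$ $(a>\lan h_j,\mu_k\ran)$ lie in $W_\A^{>\rho}\subset\A\bG_J$ for
$j\in J$. Let $P_c$ $(c\in B_J(\mu_k))$ be the global basis elements of
$U^-_{J,\A}$ which act non-trivially on the highest vector of $V_J(\mu_k)$. The
other ones lie in the left ideal generated by the above $f_j^{(a)}$
(\cite{K91}). Hence $U_{J,\A}\,g_k\subset\A\bG_J+\sum_c\A P_cg_k$.

The vector $g_k^\perp$ is $U_J$-highest and has the same reduction as $g_k$. So
the vectors $(P_cg_k)^\perp=P_cg_k^\perp$ lie in $L$, and their reductions form
the copy of $B_J(\mu_k)$ generated by $g_k^\circ$. Adding all the vectors
$[P_cg_k]_J$ to $\bG_J$ gives the required $J$-basis.
\end{proof}

Let $b$ be $i$-extremal with $|b|=\rho$, and put $l=\lan h_i,\wt b\ran$. Define
\[
\tau_i\colon\cE(b)\to\cE(S_ib),\qquad
\tau_ig=\begin{cases}[f_i^{(l)}g]_i&\text{if }l\ge0,\\
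[e_i^{(-l)}g]_i&\text{if }l\le0.\end{cases}
\]
The reduction of $\tau_ig$ is $\tf_i^{\,l}g^\circ$ or $\te_i^{\,-l}g^\circ$. The
vector $\tau_i\tau_ig$ lies in $g+\A\bG_i$ and has the same reduction as $g$. So
$\tau_i\tau_ig=g$ by \eqref{eq:unique}.

\begin{lemma}\label{lem:transport}
Let $|b|=\rho$.
\begin{enumerate}
\item Let $\bG\supset\bG_J$ be a $J$-basis, $i\in J$ and $g\in\bG\cap\cE(b)$. If
$b$ is $i$-extremal, then $\tau_ig\in\bG$. Otherwise $g\in\bG_i$.
\item There are bijections $\tau_w\colon\cE(b)\to\cE(S_wb)$ for $w\in D(b)$,
such that $\tau_1=\mathrm{id}$ for the unit element, and
$\tau_{s_iw}=\tau_i\tau_w$ whenever $w,s_iw\in D(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the first case, $\tau_ig$ lies in $\A\bG$ and its reduction lies in
$\bG^\circ$, so \eqref{eq:unique} applies. In the second case, the subset
$\bG_i$ of $\bG$ already meets $\cE(b)$.

(2) Define $\tau_w$ by composing the $\tau_i$ along a reduced word for $w$. We
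check that a braid move, of type $J$ say, does not change the result. Suppose
that the move begins at $c\in B$, and let $g\in\cE(c)$. Both alternating words
cross only open panels, so all panels around the corresponding face are open.
Hence a sequence of maps $\tau_j$ $(j\in J)$ sends $g$ to a vector $g_0$ over a
$J$-highest element. By Lemma~\ref{lem:extend}, $g_0$ belongs to a $J$-basis
$\bG\supset\bG_J$. By (1), $\bG$ contains $g$ and its images under both
alternating words. These images lie over the same element of $B$, so they are
equal. Thus $\tau_w$ is well-defined. The last assertion follows from
$\tau_i\tau_i=\mathrm{id}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:global}}
Assume (H). We claim that there are $G(b)\in\cE(b)$ for $|b|=\rho$ such that,
for all $i\in I$,
\begin{equation}\label{eq:compatible}
\begin{aligned}
&G(b)\in\bG_i&&\text{if $b$ is not $i$-extremal,}\\
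&G(S_ib)=\tau_iG(b)&&\text{if $b$ is $i$-extremal.}
\end{aligned}
\end{equation}

At edge weights, we always take the vectors of Lemma~\ref{lem:edge}. In case
(a), $G(b)$ is orthogonal to $N_i$, so $\tau_iG(b)=\tT_iG(b)$. In case (b),
$G(b)\in\bG_i$ by \eqref{eq:unique}.

Suppose that $\wt b$ is not an edge weight. A boundary panel $(w,i)$ with
$w\in D(b)$ is closed. So there is a unique vector $g\in\bG_i\cap\cE(S_wb)$, and
we attach to the panel the vector $\tau_w^{-1}g\in\cE(b)$. Consider a second
boundary panel $(w',j)$ which shares with it a face of codimension two, of type
$J$. We have $g\in\bG_J$. By Lemma~\ref{lem:transport}(1), transporting $g$
around this face from $w$ to $w'$ gives a vector of $\bG_J$, which lies in
$\bG_j$. By Lemma~\ref{lem:transport}(2), the same vector of $\cE(b)$ is
therefore attached to both panels. By Proposition~\ref{prop:slab}, one and the
same vector is attached to all boundary panels. We call it $G(b)$. The first
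condition in \eqref{eq:compatible} holds by construction. The second holds
because $D(S_ib)=D(b)s_i$. This proves the claim.

For each $J$, apply Lemma~\ref{lem:extend} to the vectors $G(b)$ for all
$J$-highest $b$ with $|b|=\rho$. We obtain a $J$-basis $\bG'_J$. Any $b$ with
$|b|=\rho$ can be moved, through open panels with types in $J$, either to a
$J$-highest element or to an element which is not $j$-extremal for some
$j\in J$. So \eqref{eq:compatible} and Lemma~\ref{lem:transport}(1) show that
$G(b)\in\bG'_J$.

In particular, $X=\bigoplus_{|b|=\rho}\A\,G(b)$ equals $\A\bG'_i\cap W_\A^\rho$
for every $i$. If $\rho<|\la|$, Lemma~\ref{lem:generate} gives $X=W_\A^\rho$. If
$\rho=|\la|$, the same equality follows from $(W_\A)_\la=\A u$ by applying
maximal divided powers. Thus (H) holds for the next value of $\rho$, with
$\bG'_J$ in place of $\bG_J$.

At the end of the induction, the $G(b)$ form a bar-invariant $\A$-basis of
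$W_\A$ which is an $i$-basis for all $i$. So their reductions form a crystal
base. They are also a basis of $L$, hence a global basis. They are almost
orthonormal by \eqref{eq:integral} and Proposition~\ref{prop:signed}. \qed

\section{Crystals of good modules}

The parameters $a_k$ in Theorem~\ref{thm:factor} may have non-zero valuations.
Then the factors have no crystal lattices, and the tensor product rule does not
apply to them. In this section, we identify the crystal in spite of this.

\begin{theorem}\label{thm:crystal}
In the situation of Theorem~\ref{thm:factor}, suppose that $M=\sL(\pi)$ has a
crystal base $(L,B)$ with $B$ simple. Then $|v(a_k)|<\kappa_{r_k}$ for all $k$,
and
\[
B\simeq B_0:=B^{r_1,m_1}\otimes\cdots\otimes B^{r_t,m_t}.
\]
\end{theorem}

\begin{proof}
Let $\la$ be the highest weight of $M$.

\smallskip\noindent\emph{Step 1: the inequalities are strict.}
Suppose that $v(a_k)=-\kappa_{r_k}$, and let $\omega$ be regular dominant. By
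\eqref{eq:val}, $\Theta_\omega$ has an eigenvalue of valuation $0$ on some
$M_\mu$ with $\mu\ne\la$. So some $b\in B_\mu$ is killed by no power of
$\Theta_\omega$. By Lemma~\ref{lem:convex}(3), $b$ is extremal. For each
$i\in I_0$, some reduced word for $t(\omega)$ ends with $s_i$. Hence
$\eps_i(b)=0$, and $\mu$ is dominant. This contradicts the simplicity of $B$. By
\eqref{eq:stringnorm}, the basis dual to $B$ is a crystal base of $M^\dagger$
isomorphic to $B$. So $v(a_k)=\kappa_{r_k}$ is excluded as well.

\smallskip\noindent\emph{Step 2: a family of bases.}
Put
\[
\Omega=\{c\in(\ko^\times)^t\mid |v(c_k)|<\kappa_{r_k}\text{ for all }k\},\qquad
M(c)=\bigotimes_kW^{r_k,m_k}_{c_k}.
\]
Then $M=M(a)$ with $a=(a_k)\in\Omega$. The product of the polarizations
identifies $M(c)^\dagger$ with $M(c^{-1})$. By Theorem~\ref{thm:global}, we may
form the module $\mathcal N$ of Theorem~\ref{thm:known}(3) for the
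$W^{r_k,m_k}$. Let $u$ be its generator. It is free over
$K[z^{\pm1}]=K[z_1^{\pm1},\dots,z_t^{\pm1}]$, with basis $G(b)$ $(b\in B_0)$.
For $c\in\Omega$, the module $M(c)$ is simple by Corollary~\ref{cor:simple}. So
the specializations of the $G(b)$ at $z=c$ span $M(c)$, and they form a basis.

For each $\eta\in\W\la$, fix $w_\eta\in\W$ with $w_\eta\la=\eta$. Let $\bi$ be a
complete word for $B_0$. If $b\in B_0$ has string data $(n_1,\dots,n_l)$ and
ends at the weight $\eta$, put
\[
x^\bi_b(z)=\tf_{i_1}^{\,n_1}\cdots\tf_{i_l}^{\,n_l}\,\tT_{w_\eta}u\in\mathcal N .
\]
For any $y\in\mathcal N$, we have $\tf_i^ky\equiv f_i^{(k)}y$ modulo
$f_i^{k+1}\mathcal N$. So \eqref{eq:global} and induction along the word give
\begin{equation}\label{eq:triangular}
x^\bi_b(z)\in z^{\nu}G(b)+\sum_{b'>_\bi\, b}K[z^{\pm1}]\,G(b')
\quad\text{for some }\nu\in\Z^t .
\end{equation}
Here $>_\bi$ is a total order on $B_0$ which compares elements of equal weight
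by the lexicographic order of their string data. Hence the $x_b^\bi(c)$ form a
basis of $M(c)$ for each $c\in\Omega$.

\smallskip\noindent\emph{Step 3: the $x_b^\bi(a)$ form a basis of $L$.}
Consider the Laurent polynomial
\[
F(z)=\det\Big(\big(x_b^\bi(z),\,x_{b'}^\bi(z^{-1})\big)\Big)_{b,b'\in B_0}.
\]
By the tensor product rule for the affinizations, $x_b^\bi(z)$ lies in their
crystal lattice and reduces to a monomial in $z$ times $b$. So $F$ has
coefficients in $\cO$, and $F\equiv1$ modulo $\fm$. By Step 2, $F$ has no zero
in $\Omega$.

By Kapranov's theorem (\cite{EKL}), a point of $\mathbb Q^t$ at which two terms
of $F$ attain the least valuation is the valuation of a zero of $F$. So a single
term dominates throughout the open box of valuations which defines $\Omega$. At
the origin this is the constant term. Hence $v(F(a))=0$.

Rescale the isomorphism $M\simeq M(a)$ so that $u\in L$ and $u^\circ\in B$. Then
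$u\in L^\dagger$ in $M(a^{-1})$. Both $L$ and $L^\dagger$ are crystal lattices,
so $x_b^\bi(a)\in L$ and $x_b^\bi(a^{-1})\in L^\dagger$. The determinant of
their pairing is a unit. Therefore these vectors are bases of $L$ and of
$L^\dagger$. In particular, we obtain a weight preserving bijection
\[
\phi_\bi\colon B_0\to B,\qquad b\mapsto x_b^\bi(a)^\circ .
\]

\smallskip\noindent\emph{Step 4: $\phi_\bi$ does not depend on $\bi$.}
Let $\bj$ be another complete word. Let $P$ and $P'$ be the matrices which
express the $x_b^\bi$ and the $x^\bj_b$ in the basis $G(b)$, and put
$Z=P^{-1}P'$. Let $S$ be an initial segment of $B_0$ for $>_\bi$. By
\eqref{eq:triangular}, the principal submatrices satisfy
$Z_{SS}=(P_{SS})^{-1}P'_{SS}$. Each of the two factors is triangular for some
order, with monomials on the diagonal. So $\det Z_{SS}=z^\nu$ for some $\nu$.

By Step 3, $Z(a)$ and $Z(a^{-1})$ have entries in $\cO$. Hence $a^\nu$ is a
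unit. The reduction of $Z(a)$ is the permutation matrix of
$\phi_\bi^{-1}\phi_\bj$, and we have shown that its leading principal minors are
non-zero. So it is the identity.

\smallskip
Write $\phi=\phi_\bi$. Given $i\in I$, choose $\bi$ beginning with $i$, by
Lemma~\ref{lem:convex}(4). If $\tf_ib\ne0$, then $x^\bi_{\tf_ib}=\tf_ix^\bi_b$.
So $\phi$ sends $i$-arrows to $i$-arrows. The number of $i$-arrows is determined
by the character, which is the same for $B_0$ and $B$. Hence $\phi$ is an
isomorphism.
\end{proof}

\begin{corollary}\label{cor:monoid}
Every good module is, over $\ko$, a tensor product of spectral shifts of KR
modules. The isomorphism classes of crystals of good modules form the free
commutative monoid on the $B^{r,m}$ $(r\in I_0,\ m\ge1)$.
\end{corollary}

\begin{proof}
By Theorems~\ref{thm:global} and~\ref{thm:known}(3), every tensor product of KR
crystals comes from a good module. Theorems~\ref{thm:factor}
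and~\ref{thm:crystal} give the first assertion and the converse, for any order
of the factors. By (Q2), we have
\[
\sum_l\dim M_{\la-l\al_i}\,x^l=\prod_{k\,:\,r_k=i}(1+x+\cdots+x^{m_k}).
\]
The cyclotomic factors of these polynomials determine the multiset of pairs
$(r_k,m_k)$.
\end{proof}

\section{Langlands duality for crystals}

Let $(a_{ij})$ be the Cartan matrix of $\g$. Let $\g'$ be either $\g$ or
${}^L\g$, with Cartan matrix $(a'_{ij})$. Fix positive integers $\gamma_i$
$(i\in I)$ such that $\gamma_ia'_{ij}=\gamma_ja_{ij}$. For $\g'={}^L\g$, the
smallest choice is the one in \eqref{eq:intro}.

Define a map $\sigma$ from the weights of $\g'$ to those of $\g$ by
$\lan h_i,\sigma\mu\ran=\gamma_i\lan h'_i,\mu\ran$. It sends $\al'_j$ to
$\gamma_j\al_j$ and commutes with $\W$. A map of crystals which lifts $\sigma$
is called a \emph{$J$-similarity} if, for $j\in J$, it multiplies $\eps_j$ by
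$\gamma_j$ and carries $\te_j,\tf_j$ to $\te_j^{\,\gamma_j},\tf_j^{\,\gamma_j}$.
Such a map commutes with $S_j$, and an element is $j$-extremal if and only if
its image is. For $J\subsetneq I$, there is a unique $J$-similarity
$B'_J(\nu)\to B_J(\sigma\nu)$ by \cite[Theorem 5.1]{K96}.

\begin{theorem}\label{thm:Langlands}
There is a unique $I$-similarity
$\sigma\colon B^{r,m}_{\g'}\to B^{r,\gamma_rm}_\g$, and it is injective.
\end{theorem}

\begin{proof}
An $I$-similarity is determined on extremal elements by their weights, and it
rescales string data. So uniqueness and injectivity follow from
Lemma~\ref{lem:convex}(4).

We construct $\sigma$ by descending induction on the norm $\rho$. Let $J$ run
over the proper subsets of $I$ with $1\le|J|\le2$. Assume that $\sigma(b)$ is
defined for $|b|>\rho$. Assume also that it extends, for each $J$, to a
$J$-similarity $\sigma_J$ on the $J$-components whose highest weights have norm
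$>\rho$. Then $\sigma_J$ extends $\sigma_i$ for $i\in J$. We shall define
$\sigma(b)$ for $|b|=\rho$ so that
\begin{enumerate}
\item[(i)] $\sigma(b)=\sigma_i(b)$ if $b$ is not $i$-extremal;
\item[(ii)] $\sigma(b)$ is $i$-extremal and $\sigma(S_ib)=S_i\sigma(b)$ if $b$
is $i$-extremal.
\end{enumerate}

If $\wt b$ is an edge weight, so is $\sigma(\wt b)$. We let $\sigma(b)$ be the
unique element of that weight. Then (i) and (ii) follow from multiplicity one
and the last assertion of Lemma~\ref{lem:edge}.

Otherwise, a boundary panel $(w,i)$ with $w\in D(b)$ determines the element
$S_w^{-1}\sigma_i(S_wb)$. Two boundary panels which share a face of type $J$
determine the same element, because $\sigma_J$ commutes with the $S_j$
$(j\in J)$. By Proposition~\ref{prop:slab}, all boundary panels determine one
element $\sigma(b)$. It satisfies (i) and the equality in (ii).

It remains to see that the panels interior to $|D(b)|$ are open for
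$\sigma(b)$. Around each boundary face of type $J$, they are open because
$\sigma_J$ is a $J$-similarity. So the alcoves of $D(b)$ which have a boundary
panel are joined to one another through panels open for $\sigma(b)$. By
Lemma~\ref{lem:convex}, they lie in a convex region whose interior panels are
all open for $\sigma(b)$. This region contains the convex hull of the boundary
of $|D(b)|$. That hull is $|D(b)|$ itself, since $|D(b)|$ is neither $E$ nor a
half-space. This proves (ii).

By (ii), $\sigma$ sends the $J$-highest elements of norm $\rho$ to $J$-highest
elements. So $\sigma_J$ extends to their components. Every element of norm
$\rho$ can be moved, through open panels with types in $J$, to a $J$-highest
element or to one which is not $j$-extremal for some $j\in J$. Hence (i) and
(ii) show that $\sigma_J$ agrees with $\sigma$ in norm $\rho$, and the induction
proceeds.
\end{proof}

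\begin{corollary}
Let $M'$ be a good $U'_q({}^L\g)$-module of highest weight $\la$. Then there is
a good $U'_q(\g)$-module $M$ of highest weight $\sigma\la$ such that the crystal
of $M'$ embeds into that of $M$ by an $I$-similarity. In particular,
$\dim M'_\mu\le\dim M_{\sigma\mu}$ for all $\mu$.
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:monoid}, the crystal of $M'$ has the form
$\bigotimes_kB^{r_k,m_k}_{{}^L\g}$. Take
$M=\bigotimes_kW^{r_k,\gamma_{r_k}m_k}$. By the tensor product rule, a tensor
product of $I$-similarities is an $I$-similarity.
\end{proof}

\end{document}
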